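\documentclass[11pt]{amsart}

\usepackage{amssymb,hyperref}

\newcommand{\iso}{\cong}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fy}{\mathfrak y}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
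\numberwithin{equation}{section}

\begin{document}

\title[Liaison classes in Gorenstein rings]{On the structure of Gorenstein liaison classes in Gorenstein rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the even Gorenstein liaison classes of codimension $c\geq 3$ in an arbitrary standard graded Gorenstein algebra over an infinite field. The links are produced by Kustin--Miller unprojection. Besides the known invariant of Rao type, one further invariant is needed. It takes values in a Grothendieck group modulo the classes of symmetric Cohen--Macaulay modules. In particular, the liaison classes of Cohen--Macaulay ideals form an abelian group, which we compute up to torsion. As an application, we show that two curves on an arithmetically Gorenstein scheme of dimension at least $4$ are evenly linked exactly when their Rao modules agree up to shift and their canonical classes agree modulo hyperplane sections of $1$-cycles.
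\end{abstract}

\maketitle

\section{Introduction}

Two subschemes of an arithmetically Gorenstein scheme $X=\Proj R$ are directly linked if they are residual to each other in an arithmetically Gorenstein subscheme. The basic problem of liaison theory is to describe the equivalence classes generated by this relation. For complete intersection links in codimension $2$ it is solved by Rao's correspondence \cite{Ra}, extended to Gorenstein rings by Nagel \cite{N1}. An invariant of Rao type is preserved by even Gorenstein liaison in every codimension \cite{Sc,N1}, and Migliore and Nagel \cite{MN} call the question of its sufficiency the main open problem of the theory. See also \cite[Question~1.6]{KMMNP} and \cite{H}.

For a general ambient ring $R$ the known results mostly concern codimension $2$. There Casanellas, Drozd and Hartshorne \cite{CDH} translated the problem into one about filtrations of maximal Cohen--Macaulay modules, and solved it for curves on a smooth quadric threefold. Recently Somasundaram \cite{So} proved that Cohen--Macaulay ideals of dimension at most $2$ in a polynomial ring, and Cohen--Macaulay monomial ideals, are glicci, that is, in the Gorenstein liaison class of a complete intersection. The same paper shows that over a nonregular ring a Cohen--Macaulay ideal need not be glicci. Thus the Rao invariant does not suffice in general, and the problem becomes that of finding a complete set of invariants. To our knowledge, none was known for general $R$ in codimension at least $3$.

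Kustin--Miller unprojection \cite{KM,PR} makes a new Gorenstein ring from a Gorenstein ring and a Gorenstein divisor in it. B\"ohm and Papadakis \cite{BP} used it as an inductive step: they reach the face ring of each cyclic polytope from smaller ones by unprojecting and then cutting by regular elements. We use the same step in liaison. If we unproject and cut by the new variable, we obtain a link which removes a cyclic Gorenstein module from a coordinate ring. The rest of the work is to decide which modules can be removed by iterating this step.

The precise statements are Theorems~\ref{thm!cm} and \ref{thm!unmixed}. In outline, assume $c\geq 3$, and let $\Gamma_c(R)$ be the Grothendieck group of graded modules of codimension at least $c$, modulo the Cohen--Macaulay modules of codimension $c$ which carry a perfect symmetric form. Then two unmixed ideals of height $c$ are evenly linked if and only if they have the same Rao invariant, up to twist, and the same class in $\Gamma_c(R)$. The liaison classes of Cohen--Macaulay ideals are in bijection with $\Gamma_c(R)$. We put no condition on the singularities of $R$, on the projective dimension of the ideals or on the characteristic. The bound $c\geq3$ is sharp, see Subsection~\ref{subs!codim2}. It enters through Lemma~\ref{lem!cyclic}, which uses three elements of a regular sequence to turn any symmetric module into a cyclic one.

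In Section~\ref{sec!chow} we express $\Gamma_c(R)\otimes\Q$ through the Chow groups of $X$. In Section~\ref{sec!curves} we compute the group exactly for curves, and Subsection~\ref{subs!examples} has examples. For instance, on a smooth complex hypersurface of degree $d$ in $\PP^n$, $n\geq5$, the Rao module classifies curves if and only if $d\leq n$.

Several earlier ideas enter the proofs. Removing Gorenstein pieces one at a time is analogous to the filtrations of \cite{CDH}, and to Nagel's result that adding a quasi-Gorenstein summand preserves the even liaison class of a module \cite{N2}. Lemma~\ref{lem!group} is a variant of an argument of Thomason \cite{T}. Lemma~\ref{lem!cyclic} reverses the sublagrangian reduction of Witt theory \cite{QSS}, and Lemma~\ref{lem!hull} is modelled on the hulls of Auslander and Buchweitz \cite{AB}.

We leave open the description of the torsion of $\Gamma_c(R)$ for subschemes of dimension at least $2$.

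\section{Preliminaries}

Assume $k$ is an infinite field, $R$ is a standard graded Gorenstein $k$-algebra with homogeneous maximal ideal $\fm$, and $2\leq c\leq\dim R$. Ideals and elements are homogeneous. Modules are graded and finitely generated, and maps have degree $0$. An ideal $I$ is called Cohen--Macaulay or Gorenstein if $R/I$ is. A \emph{complete intersection} is an ideal generated by a regular sequence of length $c$. Our reference for commutative algebra is \cite{BH}.

We use two consequences of prime avoidance.
\begin{enumerate}
\item[(P1)] Assume $\mathfrak a$ is an ideal of height at least $c$. Every regular sequence of length less than $c$ can be extended by an element of $\mathfrak a$ of any prescribed degree above a bound depending only on $\mathfrak a$.
\item[(P2)] Assume $A$ is a Cohen--Macaulay quotient of $R$, that $u,\ell\in A$ are regular elements with $\deg\ell=1$, and that $\deg a=\deg u+j$ with $j\geq0$. Then $a+\lambda\ell^ju$ is regular for all but finitely many $\lambda\in k$.
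\end{enumerate}

Denote by $\cM$ the category of modules whose annihilator has height at least $c$. A module is \emph{pure} if all its associated primes have height $c$. A proper ideal $I$ is \emph{unmixed} if $R/I$ is pure. Denote by $\cC$ the category of those $M\in\cM$ with $\Ext^i_R(M,R)=0$ for $i>c$. It consists of $0$ and the Cohen--Macaulay modules of codimension $c$, and it is closed under extensions and kernels of surjections.

For $M\in\cM$ we set $M^\vee=\Ext^c_R(M,R)$. Up to twist, this is $\Hom_R(M,R/\fc)$ for any complete intersection $\fc\subset\Ann M$. The functor $M\mapsto M^\vee$ is an exact duality on $\cC$.

\subsection{Gorenstein liaison}

Assume $I$ is unmixed and $G\subsetneq I$ is a Gorenstein ideal of height $c$. Then $I'=G:I$ is unmixed, $G:I'=I$, and $I'$ is Cohen--Macaulay if and only if $I$ is \cite{PS,Sc}. We say that $I$ and $I'$ are \emph{directly linked} by $G$. Two ideals are \emph{linked} if a chain of direct links joins them. We write $I\approx J$, and say that they are \emph{evenly linked}, if the chain can be chosen of even length.

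Assume $\fb$ is generated by a regular sequence of length $c-1$. Set $B=R/\fb$, and let $\cK$ be obtained from $B$ by inverting all homogeneous regular elements. For an unmixed ideal $I\supset\fb$ we write $\bar I=I/\fb$, and
\[
\bar I^{-1}=\{w\in\cK \mid w\bar I\subset B\}=\Hom_B(\bar I,B).
\]
The following lemma is standard, compare \cite{KMMNP}.

\begin{lemma}\label{lem!bilink}
We have $(\bar I^{-1})^{-1}=\bar I$. If $w$ is a homogeneous unit of $\cK$ with $w\bar I\subset\fm B$, then the preimage of $w\bar I$ in $R$ is unmixed and evenly linked to $I$. In particular, $\fb+fI\approx I$ for every $B$-regular $f\in\fm$.
\end{lemma}

\begin{proof}
Choose a regular element $u\in\fm\bar I$. Then $uB$ links $\bar I$ to $uB:_B\bar I=u\bar I^{-1}$. Linking back gives $\bar I=uB:_Bu\bar I^{-1}=(\bar I^{-1})^{-1}$. Now $wu\in u\bar I^{-1}$ is regular, and $wuB:_Bu\bar I^{-1}=B\cap w\bar I=w\bar I$. This gives the second link.
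\end{proof}

\subsection{Kustin--Miller unprojection}\label{subs!km}

Assume $Q\supset\fb$ is a Gorenstein ideal of height $c$. The module $\bar Q^{-1}/B=\Ext^1_B(R/Q,B)$ is a twist of the canonical module of $R/Q$. It is therefore cyclic, with a generator of degree $a(B)-a(R/Q)$, where $a(\cdot)$ is the $a$-invariant. Choose $\phi$ of this degree with $\bar Q^{-1}=B+B\phi$. The \emph{unprojection ring} of $\bar Q\subset B$ is
\[
S=B[T]/(Tu-\phi u \mid u\in\bar Q),
\]
see \cite{KM,PR}. We need its section $S/(T)=B/\phi\bar Q$.

\begin{lemma}\label{lem!section}
Assume $\phi$ is a unit of $\cK$ of positive degree. Then $\phi\bar Q=B\cap\phi B$, and the preimage of $\phi\bar Q$ in $R$ is a Gorenstein ideal of height $c$.
\end{lemma}

\begin{proof}
If $b\in B$ and $\phi b\in B$, then $b\bar Q^{-1}\subset B$, so $b\in\bar Q$ by Lemma~\ref{lem!bilink}. This proves the equality. The proper ideal $\phi\bar Q$ contains a regular element and is a maximal Cohen--Macaulay $B$-module. Hence $B/\phi\bar Q$ is Cohen--Macaulay of dimension $\dim B-1$. Its canonical module is a twist of $(\phi\bar Q)^{-1}/B=(B\phi^{-1}+B)/B$, which is cyclic.
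\end{proof}

\subsection{The two invariants}\label{subs!invariants}

We call $M\in\cC$ \emph{symmetric} if, for some complete intersection $\fc=(f_1,\dots,f_c)\subset\Ann M$, there is a homogeneous symmetric bilinear form $\beta\colon M\times M\to R/\fc$ such that $M\to\Hom_R(M,R/\fc)$ is bijective. We define the \emph{weight} $b$ of $\beta$ by
\[
\deg\beta(u,v)=\deg u+\deg v+b+\textstyle\sum_i\deg f_i .
\]
If $\fc'=(f_1',\dots,f_c')\subset\fc$ is another complete intersection, then $R/\fc$ is identified with $(\fc':\fc)/\fc'$ by multiplication with an element of degree $\sum\deg f_i'-\sum\deg f_i$. Any two complete intersections contain a third. So a symmetric module has a form of the same weight for \emph{every} complete intersection in its annihilator.

The cyclic symmetric modules are the twists of the modules $R/G$ with $G$ Gorenstein of height $c$. For $M\in\cC$ and $t\in\Z$, the module $M\oplus M^\vee(t)$ is symmetric, with the form $((u,\alpha),(v,\alpha'))\mapsto\alpha(v)+\alpha'(u)$. We define
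\[
\Gamma_c(R)=K_0(\cM)\big/\langle\,[M] \mid M\text{ symmetric}\,\rangle .
\]
Denote by $\cF$ the class of modules having a finite filtration with symmetric quotients.

\begin{lemma}\label{lem!group}
\emph{(a)} In $\Gamma_c(R)$ we have $[M^\vee]=-[M]$ for $M\in\cC$, and $[M(t)]=[M]$ for $M\in\cM$. Every element is the class of a module in $\cC$.

\emph{(b)} If $M\in\cC$ has class $0$ in $\Gamma_c(R)$, then $M\oplus P\in\cF$ for some $P\in\cF$.
\end{lemma}

\begin{proof}
Taking syzygies over a Gorenstein ring $R/\fc$ shows that each module in $\cM$ has a finite resolution by modules in $\cC$. By the resolution theorem \cite[II.7.6]{W}, $K_0(\cC)=K_0(\cM)$. Part (a) now follows from the symmetry of $M\oplus M^\vee(t)$.

For (b), call $M,N\in\cC$ equivalent if $M\oplus P\iso N\oplus P'$ for some $P,P'\in\cF$. The equivalence classes form a group $A$ under direct sum, in which $M^\vee$ is inverse to $M$. Assume $0\to M'\to M\to M''\to0$ is exact in $\cC$. Then $M'\oplus M''\oplus M^\vee$ has the submodule $M''\oplus M''^\vee$, with quotient $M'\oplus M'^\vee$, so it lies in $\cF$. Hence the map $\cC\to A$ is additive on exact sequences. It therefore factors through $\Gamma_c(R)$, which proves (b).
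\end{proof}

For an unmixed ideal $I$ we set
\[
\gamma(I)=[R/I]\in\Gamma_c(R),\qquad D(I)=\tau_{>c}\RHom_R(R/I,R).
\]
The truncation $D(I)$, an object of the derived category of graded $R$-modules, is the invariant of Rao type. It is zero if and only if $I$ is Cohen--Macaulay. For a curve its only cohomology is the dual of the Rao module $H^1_\fm(R/I)$.

\begin{lemma}\label{lem!necessary}
If $I\approx J$, then $\gamma(I)=\gamma(J)$ and $D(I)\iso D(J)(t)$ for some $t\in\Z$. Linked Cohen--Macaulay ideals have the same $\gamma$.
\end{lemma}

\begin{proof}
We may assume that $I$ and $J$ are directly linked to the same ideal $I'$, by $G$ and $G'$. Since $I/G$ is a twist of $(R/I')^\vee$, we have $\gamma(I)=-[(R/I')^\vee]$. The same holds for $J$, so $\gamma(I)=\gamma(J)$. If $I'$ is Cohen--Macaulay, this class equals $\gamma(I')$.

Choose a complete intersection $\fc\subset G\cap G'$. A twist of $R/G$ embeds in $R/\fc$ with cokernel in $\cC$, and the embedding identifies $I/G$ with $(\fc:I')/\fc$. Hence a twist of $R/I$ embeds in $R/(\fc:I')$ with cokernel in $\cC$. So $D(I)$ is a twist of $D(\fc:I')$, and so is $D(J)$.
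\end{proof}

\section{The main theorem for Cohen--Macaulay ideals}

Assume $I$ is unmixed and $M\in\cM$. We call a map $\pi\colon I\to M$ \emph{admissible} if $\Ext^c_R(\pi,R)=0$. This property is preserved by restricting to a smaller unmixed ideal and by composing with a map $M\to N$. It holds for a map to a direct sum if it holds for the components. If $I$ is Cohen--Macaulay, then $\Ext^c_R(I,R)=0$, so every map is admissible. If $M$ is pure, then $\ker\pi$ is unmixed.

Assume $\fb\subset\ker\pi$ is generated by a regular sequence of length $c-1$. Then $\Ext^{c-1}_R(\fb,R)=\Ext^c_R(R/\fb,R)=0$, so $\Ext^c_R(I/\fb,R)$ injects into $\Ext^c_R(I,R)$. Hence
\begin{equation}\label{eqn!adm}
\pi\text{ is admissible}\iff \Ext^c_R(M,R)\to\Ext^c_R(I/\fb,R)\text{ is zero.}
\end{equation}

Assume now that $M$ is pure, and that $g_1,\dots,g_{c-1},f$ is a regular sequence with $g_i\in\ker\pi$. Set $\fb=(g_1,\dots,g_{c-1})$ and $I^+=\fb+fI$. Since $I^+/\fb\iso(I/\fb)(-\deg f)$, there is a map
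\[
\pi^+\colon I^+\to M(-\deg f),\qquad \pi^+(g_i)=0,\quad\pi^+(fa)=\pi(a).
\]
We call it a \emph{basic double link} of $\pi$. It has the same image as $\pi$, and by (\ref{eqn!adm}) it is admissible if $\pi$ is. For every map $\rho$ from $M$ to a pure module, Lemma~\ref{lem!bilink} gives
\[
\ker(\rho\pi^+)=\fb+f\ker(\rho\pi)\approx\ker(\rho\pi).
\]
The case $\rho=0$ says that $I^+\approx I$. Finally, apply (P2) with $u=g_1$. It shows that if $\deg f$ is large, then finitely many given elements of $\im\pi$ lift to $R$-regular elements of $I^+$.

\begin{lemma}\label{lem!add}
Assume $M$ is pure, $\pi\colon I\to M$ is admissible and $P\in\cM$. There are an iterated basic double link $\pi^+\colon I^+\to M(-d)$ of $\pi$ and an admissible map $\psi\colon I^+\to P(-d)$ such that $(\pi^+,\psi)$ has image $(\im\pi\oplus P)(-d)$.
\end{lemma}

\begin{proof}
The module $P$ is a quotient of a direct sum of modules $(R/\fc)(j)$ with $\fc$ a complete intersection. Adding these summands to $M$ one at a time, we reduce to $P=(R/\fc)(j)$. By (P1) we can choose $g_i\in\fc\cap\ker\pi$ and $f\in\fc$ with $\deg g_1=\deg f-j$.

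The Koszul relations on $g_1,\dots,g_{c-1},f$ have coefficients in $\fc$. So there is a map $(\fb,f)\to P(-\deg f)$ sending $g_1$ to $1$ and the other generators to $0$. It is admissible because $(\fb,f)$ is Cohen--Macaulay. Let $\psi$ be its restriction to $I^+$. Then $(\pi^+,\psi)$ sends $g_1$ to $(0,1)$, the other $g_i$ to $0$, and $fa$ to $(\pi(a),0)$.
\end{proof}

Taking $M=0$ and $I$ a complete intersection, we obtain:
\begin{equation}\label{eqn!host}
\begin{gathered}
\text{every $P\in\cM$ has a twist which is a quotient of an ideal $I_0$}\\
\text{that is evenly linked to a complete intersection.}
\end{gathered}
\end{equation}
Such an $I_0$ is Cohen--Macaulay, and $\gamma(I_0)=0$.

We call $M\in\cC$ \emph{removable} if $\ker\pi\approx I$ for every unmixed ideal $I$ and every admissible surjection $\pi$ from $I$ to a twist of $M$. The next two lemmas are the heart of the paper. Their proofs are in Subsections~\ref{subs!pfkm} and \ref{subs!pfcyclic}.

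\begin{lemma}\label{lem!km}
If $Q$ is a Gorenstein ideal of height $c$, then $R/Q$ is removable.
\end{lemma}

\begin{lemma}\label{lem!cyclic}
Assume $c\geq3$ and $M\neq0$ is symmetric. There are symmetric modules $M=M_0,M_1,\dots,M_s$, with $M_s$ cyclic, such that for each $i<s$ there are exact sequences in $\cC$
\[
0\to P_1\to K\oplus P_2\to M_{i+1}\to0,\qquad 0\to K\to M_i\oplus P_3\to P_4\to0,
\]
in which every $P_j$ is filtered by twists of $R/\fc$ for a complete intersection $\fc$.
\end{lemma}

\begin{prop}\label{prop!remove}
Assume $c\geq3$.

\emph{(a)} Every $M\in\cC$ with class $0$ in $\Gamma_c(R)$ is removable.

\emph{(b)} Assume $\pi_i\colon I\to N_i$, for $i=1,2$, are admissible surjections onto modules in $\cC$ with the same class in $\Gamma_c(R)$. Then $\ker\pi_1\approx\ker\pi_2$.
\end{prop}

\begin{proof}
We suppress twists. We first prove two closure properties.

\emph{An extension of removable modules is removable.} Assume $0\to M'\to M\to M''\to0$ is exact in $\cC$ and $\pi\colon I\to M$ is an admissible surjection. The composite $I\to M''$ is admissible. Denote its kernel by $I''$. The map $M^\vee\to M'^\vee$ is onto, and its composite with $M'^\vee\to\Ext^c_R(I'',R)$ factors through $\Ext^c_R(\pi,R)=0$. So the surjection $I''\to M'$ is admissible. If $M'$ and $M''$ are removable, we get $I\approx I''\approx\ker\pi$.

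\emph{If $P$ and $M\oplus P$ are removable, so is $M$.} Given an admissible surjection $\pi\colon I\to M$, apply Lemma~\ref{lem!add} and set $J=\ker(\pi^+,\psi)$. Then $J$ is the kernel of admissible surjections $I^+\to M\oplus P$ and $\ker\pi^+\to P$. Hence $I\approx I^+\approx J\approx\ker\pi^+\approx\ker\pi$.

Now consider the sequences of Lemma~\ref{lem!cyclic}. By Lemma~\ref{lem!km}, the module $M_s$ and all the $P_j$ are removable. If $M_{i+1}$ is removable, then so are, in turn, $K\oplus P_2$, $K$, $M_i\oplus P_3$ and $M_i$. Thus symmetric modules are removable, and so are all modules in $\cF$. Part (a) follows from Lemma~\ref{lem!group}(b).

For (b), apply Lemma~\ref{lem!add} to $\pi=(\pi_1,\pi_2)$ and $P=N_1\oplus N_1^\vee$, and write $\psi=(\psi_0,\psi_1)$. For $i=1,2$ the map
\[
(\pi_i^+,\psi_0,\psi_1)\colon I^+\to N_i\oplus N_1\oplus N_1^\vee
\]
is an admissible surjection. Its kernel $J_i$ is also the kernel of admissible surjections $\ker\pi_i^+\to N_1\oplus N_1^\vee$ and $\ker\psi_0\to N_i\oplus N_1^\vee$. Both targets have class $0$. By (a),
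\[
\ker\pi_i\approx\ker\pi_i^+\approx J_i\approx\ker\psi_0,
\]
and the last ideal does not depend on $i$.
\end{proof}

\begin{theorem}\label{thm!cm}
Assume $c\geq3$. For Cohen--Macaulay ideals $I,J\subset R$ of height $c$ the following are equivalent: $I$ and $J$ are linked; $I$ and $J$ are evenly linked; $\gamma(I)=\gamma(J)$. The map $\gamma$ is a bijection from the set of liaison classes of such ideals onto $\Gamma_c(R)$. In particular, $I$ is glicci if and only if $\gamma(I)=0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem!necessary}, linked ideals have the same $\gamma$. Conversely, assume $\gamma(I)=\gamma(J)$. Choose a regular sequence $g_1,\dots,g_{c-1},f$ with $g_i\in I\cap J$, and set $\fb=(g_1,\dots,g_{c-1})$. The complete intersection $(\fb,f)$ surjects onto twists of $R/I$ and $R/J$, with kernels $\fb+fI$ and $\fb+fJ$. These kernels are evenly linked by Proposition~\ref{prop!remove}(b), so $I\approx J$ by Lemma~\ref{lem!bilink}.

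Every element of $\Gamma_c(R)$ is the class of some $P\in\cC$. The kernel of a surjection $I_0\to P(-d)$ as in (\ref{eqn!host}) is a Cohen--Macaulay ideal with this class.
\end{proof}

\begin{example}
Assume $k$ is algebraically closed and $c=\dim R-1\geq3$. The group $K_0(\cM)$ is generated by the twists of $k$ and of the coordinate rings $k[t]$ of points. Here $k[t]$ is symmetric and $[k]=[k[t]]-[k[t](-1)]$, so $\Gamma_c(R)=0$. Hence every zero-dimensional subscheme of $\Proj R$ is glicci inside $\Proj R$, whatever the singularities of $R$.
\end{example}

\subsection{The case $c=2$}\label{subs!codim2}

Theorem~\ref{thm!cm} fails for $c=2$. Assume $R$ is the coordinate ring of a smooth complex quadric of dimension at least $5$. Every maximal Cohen--Macaulay $R$-module is a direct sum of free modules and twists of spinor modules, and the latter have rank at least $4$ \cite{Kn}.

If $G$ is Gorenstein of height $2$, a generator of $\Ext^1_R(G,R)$ gives an extension $0\to R(t)\to E\to G\to0$ with $E$ maximal Cohen--Macaulay of rank $2$. So $E$ is free and $G$ is a complete intersection. Linking by complete intersections preserves finiteness of the projective dimension of Cohen--Macaulay ideals \cite{PS}. Hence all glicci ideals of height $2$ have finite projective dimension.

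Let $M\in\cC$ be a spinor module modulo a regular sequence of length $2$. Apply (\ref{eqn!host}) to $P=M\oplus M^\vee$. The kernel of $I_0\to P(-d)$ is Cohen--Macaulay and has $\gamma=0$. It has infinite projective dimension, so it is not glicci.

\subsection{Proof of Lemma~\ref{lem!km}}\label{subs!pfkm}

Assume $\pi\colon I'\to(R/Q)(t)$ is an admissible surjection with kernel $I$. We must show that $I\approx I'$. After a basic double link we may assume that $\pi(z)=1$ for an $R$-regular element $z$. Then $I'=I+(z)$ and $I:z=Q$.

By (P1) we can extend $z$ to a regular sequence by $c-1$ elements of $I$ of large degree. Let $\fb$ be the ideal they generate, and set $B=R/\fb$. Then $\fb\subset I\subset Q$, and $z$ is $B$-regular. We take the degrees so large that
\[
a(B)>a(R/Q)+\deg z
\]
and that they exceed the degrees of the generators of $I'$. The second condition gives $I'\neq(\fb,z)$, because $I'$ is not principal.

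On $B$-modules the functors $\Ext^c_R(-,R)$ and $\Ext^1_B(-,B)$ agree up to twist. By (\ref{eqn!adm}), the connecting map
\[
\bar I^{-1}=\Hom_B(\bar I,B)\to\Ext^1_B(\bar I'/\bar I,B)
\]
is therefore surjective. Multiplication by $z$ maps the sequence $0\to\bar Q\to B\to R/Q\to0$ to the sequence $0\to\bar I\to\bar I'\to\bar I'/\bar I\to0$, and is bijective on the right. Thus the connecting map is identified with the map $\bar I^{-1}\to\bar Q^{-1}/B$, $w\mapsto zw$.

It follows that the element $\phi$ of Subsection~\ref{subs!km} can be chosen of the form $\phi=zw$ with $w\in\bar I^{-1}$. Here $\deg w=a(B)-a(R/Q)-\deg z>0$. We may add to $w$ any element of $B$ of the same degree. By (P2) we can therefore assume that $w$ is a unit of $\cK$. Then $\phi$ is a unit of positive degree.

Denote by $G$, $I_1$ and $I_2$ the preimages in $R$ of
\[
\phi\bar Q,\qquad w\bar I,\qquad zB:_B\bar I' .
\]
By Lemma~\ref{lem!section}, $G$ is Gorenstein of height $c$. By Lemma~\ref{lem!bilink}, $I_1$ is unmixed and $I_1\approx I$. The ideal $I_2$ is directly linked to $I'$ by $(\fb,z)$.

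Since $zQ\subset I$, we have $G\subset I_1$. For $v\in B$, the equality $\phi\bar Q=B\cap zwB$ gives
\[
vw\bar I\subset\phi\bar Q\iff v\bar I\subset zB\iff v\bar I'\subset zB.
\]
Hence $G:I_1=I_2$. So $I'$ and $I_1$ are both directly linked to $I_2$, and $I'\approx I_1\approx I$. \qed

\subsection{Proof of Lemma~\ref{lem!cyclic}}\label{subs!pfcyclic}

We first show how to merge two generators into one, under a condition on degrees. We then show that the condition can be met at every step.

\smallskip
\emph{The construction.} Assume $M$ is symmetric with a form of weight $b$, and is generated by $u_1,\dots,u_r$, $r\geq2$, of degrees $d_1,\dots,d_r$. We allow $u_1=0$, and then $d_1$ may be any integer. Assume $\fc=(x,y,z,f_4,\dots,f_c)\subset\Ann M$ is a complete intersection. Set $\sigma=\sum_{i\geq4}\deg f_i$, and assume that
\begin{equation}\label{eqn!degrees}
d_1-\deg x=d_2-\deg y,\qquad 2\deg z=-(d_1+d_2+b+\sigma).
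\end{equation}
We set
\[
\Lambda=R/\fc,\qquad\Lambda'=R/(x^3,y^3,z^2,f_4,\dots,f_c),\qquad\eta=x^2y^2z\in\Lambda'.
\]
Multiplication by $\eta$ identifies $\Lambda$, up to twist, with the annihilator of $\fc$ in $\Lambda'$. Let $\beta\colon M\times M\to\Lambda$ be the form, and choose homogeneous lifts $b_{ij}=b_{ji}\in R$ of $\beta(u_i,u_j)$.

Let $V$ be the free module with basis $\epsilon,e_3,\dots,e_r$, where $\deg\epsilon=d_1-\deg x$ and $\deg e_j=d_j$. Define a symmetric form $\theta\colon V\times V\to\Lambda'$ by setting, for $i,j\geq3$,
\begin{align*}
\theta(e_i,e_j)&=b_{ij}\,x^2y^2z,\\
\theta(\epsilon,e_j)&=(b_{1j}\,xy^2+b_{2j}\,x^2y)\,z,\\
\theta(\epsilon,\epsilon)&=(b_{11}\,y^2+b_{12}\,xy+b_{22}\,x^2)\,z+x^2y^2 .
\end{align*}
It is homogeneous of weight $b$. Indeed, the first equation of (\ref{eqn!degrees}) gives the right degree to the terms containing some $b_{ij}$, and the second gives it to the term $x^2y^2$. Set $e_1=x\epsilon$ and $e_2=y\epsilon$. Using $x^3=y^3=z^2=0$ we find, for all $1\leq i,j\leq r$,
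\begin{equation}\label{eqn!theta}
\theta(e_i,e_j)=b_{ij}\eta,\qquad\theta(z\epsilon,e_j)=0,\qquad\theta(z\epsilon,\epsilon)=\eta .
\end{equation}

Let $W=\fc\epsilon\oplus Re_3\oplus\dots\oplus Re_r$. As $\fc$ annihilates $M$, there is a surjection $p\colon W\to M$ sending $e_j$ to $u_j$ for all $j$, and sending $z\epsilon$ and the $f_i\epsilon$ to $0$. By (\ref{eqn!theta}),
\[
\theta(v,v')=\beta(pv,pv')\,\eta\qquad\text{for }v,v'\in W.
\]
Denote by $U$ the kernel of $p$ and by $N$ the radical of $\theta$. Pairing with $z\epsilon$ shows that $N\subset W$. Since $\beta$ is perfect, it follows that $N\subset U$.

For $v\in U$ we have $\theta(v,W)=0$, so $\theta(v,\epsilon)$ is annihilated by $\fc$. The map $U\to\eta\Lambda'$, $v\mapsto\theta(v,\epsilon)$, has kernel $N$, and it sends $z\epsilon$ to $\eta$. Thus $M'=V/N$ has a filtration
\[
L=U/N\ \subset\ K=W/N\ \subset\ M'
\]
with successive quotients $\Lambda$, $M$, $\Lambda$, up to twist. In particular, $K$ and $M'$ lie in $\cC$. The module $M'$ is a $\Lambda'$-module, since it embeds in $\Hom_R(V,\Lambda')$.

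The map $M'\to\Hom_R(M',\Lambda')$ given by $\theta$ carries this filtration into the dual filtration. It is bijective on the outer quotients because $\theta(z\epsilon,\epsilon)=\eta$, and on the middle one because $\beta$ is perfect. Hence $M'$ is symmetric of weight $b$. It is generated by the $r-1$ elements $\epsilon,e_3,\dots,e_r$, and is annihilated by $z^2,f_4,\dots,f_c$.

Consider the maps $(v,a)\mapsto v+a\epsilon$ and $v\mapsto(pv,\theta(v,\epsilon))$. Up to twists of the terms other than $K$, $M$ and $M'$, they give exact sequences
\[
0\to\fc\Lambda'\to K\oplus\Lambda'\to M'\to0,\qquad
0\to K\to M\oplus\Lambda'\to\Lambda'/\eta\Lambda'\to0 .
\]
The ring $R/(f_4,\dots,f_c)$ is free over $k[x,y,z]$. So $\fc\Lambda'$, $\Lambda'$ and $\Lambda'/\eta\Lambda'$ are filtered by twists of $\Lambda$. These are the sequences required in the lemma.

\smallskip
\emph{The choice of degrees.} Fix a regular sequence $w,f_4,\dots,f_c$ in $\Ann M$, and a linear form $\ell$ which is regular modulo $(f_4,\dots,f_c)$. Consider the condition
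\begin{equation}\label{eqn!low}
-(d_1+d_2+b+\sigma)\ \text{ is even and at least }2\deg w .
\end{equation}
At the start we achieve it by adding to the generators of $M$ the element $u_1=0$, with $d_1$ very negative and of the right parity.

Given (\ref{eqn!low}), some $z=w\ell^j$ satisfies the second equation of (\ref{eqn!degrees}). By (P1) we can then choose $x,y\in\Ann M$ satisfying the first equation, with $\deg x$ any sufficiently large integer. So $\deg\epsilon=d_1-\deg x$ can be any sufficiently negative integer. If $r\geq3$, we choose it so that (\ref{eqn!low}) holds for $M'$, with the generators $\epsilon,e_3,\dots,e_r$ and with $z^2$ in place of $w$. After $r-1$ steps we reach a cyclic module. \qed

\section{The main theorem for unmixed ideals}

The Rao invariant is used through the following lemma, which we prove in Subsection~\ref{subs!pfhull}.

\begin{lemma}\label{lem!hull}
Assume $I,J$ are unmixed and $D(I)\iso D(J)(t)$. There is a pure module $Y$ containing $R/I$ and $(R/J)(-t)$ as submodules, with both quotients in $\cC$.
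\end{lemma}

\begin{theorem}\label{thm!unmixed}
Assume $R$ is a standard graded Gorenstein algebra over an infinite field, and $I,J\subset R$ are unmixed ideals of height $c\geq3$. Then $I$ and $J$ are evenly linked if and only if $D(I)\iso D(J)(t)$ for some $t\in\Z$ and $\gamma(I)=\gamma(J)$ in $\Gamma_c(R)$.
\end{theorem}

\begin{proof}
The conditions are necessary by Lemma~\ref{lem!necessary}. Assume they hold, and let $Y$ be as in Lemma~\ref{lem!hull}. By (\ref{eqn!host}) there is a surjection from a Cohen--Macaulay ideal $I_0$ onto a twist of $Y$. After one more basic double link, the generators of the two cyclic submodules lift to $R$-regular elements $z_1,z_2\in I_0$. Denote by $\fy$ the kernel of the surjection. It is unmixed, and $\fy:z_1=I$, $\fy:z_2=J$.

The ideal $\fy+(z_1)$ is Cohen--Macaulay, because $I_0/(\fy+(z_1))\in\cC$. Extend $z_1$ to a regular sequence by $c-1$ elements of $\fy$, and let $\fb\subset\fy\subset I$ be the ideal they generate. Then
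\[
N_1=(\fy+(z_1))/(\fb,z_1)
\]
lies in $\cC$. The natural map $\pi_1\colon\fy\to N_1$ is surjective. It is admissible, being the restriction of a map on a Cohen--Macaulay ideal. Its kernel is
\[
\fy\cap(\fb,z_1)=\fb+z_1I\approx I .
\]
Hence $[N_1]=\gamma(I)-\gamma(\fy)$.

In the same way, $z_2$ gives an admissible surjection $\pi_2\colon\fy\to N_2\in\cC$ with $\ker\pi_2\approx J$ and $[N_2]=\gamma(J)-\gamma(\fy)$. So $[N_1]=[N_2]$, and Proposition~\ref{prop!remove}(b) gives $I\approx J$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem!hull}}\label{subs!pfhull}

We work in the bounded derived category of graded $R$-modules. As $R$ is Gorenstein, $Z\mapsto Z^*=\RHom_R(Z,R)$ is a duality on it. Set $M_1=R/I$ and $M_2=(R/J)(-t)$. Both $M_1^*$ and $M_2^*$ map to $D(I)$, bijectively on cohomology in degrees greater than $c$. Form a triangle
\[
Z\to M_1^*\oplus M_2^*\to D(I)\to Z[1],
\]
and set $Y=Z^*$. This complex receives maps from $M_1$ and $M_2$, and has the following properties.
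\begin{enumerate}
\item[(i)] For $\nu=1,2$, the map $H^i(Y^*)\to\Ext^i_R(M_\nu,R)$ is surjective for $i=c$ and bijective for $i>c$.
\item[(ii)] $H^j(Y)\in\cM$ for all $j$, and $H^j(Y)=0$ for $j<0$.
\end{enumerate}
Property (i) follows from the long exact sequence of the triangle. That sequence also shows that $H^i(Z)$ vanishes for $i<c$ and has codimension at least $i$ for $i\geq c$. Hence $\Ext^{i+j}_R(H^i(Z),R)=0$ for $j<0$, which gives (ii).

We now turn $Y$ into a module while keeping (i) and (ii). Assume the top nonzero cohomology of $Y$ is in degree $r\geq1$. The finitely generated module $\bigoplus_j\Hom(Y,Y(j))$ vanishes at all primes of height less than $c$. So it is annihilated by a regular sequence $q_1,\dots,q_c$.

An element of degree $j$ of $H^r(Y)$ is a morphism $R(-j)[-r]\to Y$. Since each $q_i$ acts as zero on $Y$, this morphism extends successively over the cones $(R/(q_1,\dots,q_i))(-j)[-r]$. Doing this for a set of generators gives a morphism $E[-r]\to Y$, with $E\in\cC$, which is surjective on $H^r$.

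Let $Y'$ be its cone. It satisfies (ii) and has no cohomology in degrees $\geq r$. The cone of $Y'^*\to Y^*$ is $E^\vee[r-c]$, whose cohomology is in degree $c-r<c$. So $Y'$ also satisfies (i). Repeating this, we may assume that $Y$ is a module in $\cM$.

At a prime of height $c$ the functor $\Ext^c_R(-,R)$ becomes Matlis duality. So by (i) the map $M_\nu\to Y$ is injective at all such primes. It is then injective, because $M_\nu$ is pure. By (i) and the long exact sequence, $\Ext^i_R(Y/M_\nu,R)=0$ for $i>c$. Hence $Y/M_\nu\in\cC$, and $Y$ is pure. \qed

\section{Interpretation in terms of Chow groups}\label{sec!chow}

From now on $k$ is algebraically closed and $X=\Proj R$. We denote by $h$ the hyperplane class and by $\CH_j(X)$ the Chow group of $j$-cycles. We assume $e=\dim X-c\geq0$, so unmixed ideals define subschemes of dimension $e$.

Denote by $K^{(e)}$ the Grothendieck group of coherent sheaves on $X$ with support of dimension at most $e$. It is the quotient of $K_0(\cM)$ by the classes of the twists of $k$. The module $k$ is the cokernel of multiplication by a linear form on the coordinate ring of a point. So $[k]=0$ in $\Gamma_c(R)$, and $\Gamma_c(R)$ is a quotient of $K^{(e)}$. Define an endomorphism of $K^{(e)}$ by
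\[
\delta[F]=\textstyle\sum_i(-1)^i\,[\mathcal Ext^{c+i}(F,\omega_X)] .
\]
Recall that $\omega_X$ is a twist of $\cO_X$.

\begin{prop}\label{prop!rational}
There is an isomorphism
\[
\Gamma_c(R)\otimes\Q\ \iso\bigoplus_{\substack{0\leq j<e\\ e-j\text{ odd}}}\big(\CH_j(X)/h\cdot\CH_{j+1}(X)\big)\otimes\Q .
\]
\end{prop}

\begin{proof}
Let $A$ be the quotient of $K^{(e)}\otimes\Q$ by all differences $[F(1)]-[F]$. By Lemma~\ref{lem!group}(a), the group $\Gamma_c(R)\otimes\Q$ is a quotient of $A/(1+\delta)A$. The class of a symmetric module is fixed by $\delta$ in $A$, so it lies in $(1+\delta)A$. Hence $\Gamma_c(R)\otimes\Q=A/(1+\delta)A$.

We use the Riemann--Roch isomorphism $\tau$ between the rational Grothendieck and Chow groups of a projective scheme \cite[Theorem~18.3, Corollary~18.3.2]{F}. It commutes with closed embeddings and turns twisting into multiplication by $\exp(h)$. It turns Grothendieck duality into multiplication by $(-1)^j$ on $j$-cycles \cite[Example~18.3.19]{F}.

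Take the limit over all closed subschemes of $X$ of dimension at most $e$. Writing $Z_e(X)$ for the group of $e$-cycles, we get
\[
A\iso\Big(Z_e(X)\oplus\bigoplus_{j<e}\CH_j(X)/h\cdot\CH_{j+1}(X)\Big)\otimes\Q ,
\]
where $\delta$ acts on the part of dimension $j$ by $(-1)^{e-j}$. The proposition follows.
\end{proof}

\section{The liaison classes of curves}\label{sec!curves}

Assume $e=1$. A \emph{curve} is a closed subscheme of $X$ of pure dimension $1$ without embedded points. Denote by $z(F)$ the $1$-cycle of a sheaf $F$. Quillen's localization sequence \cite[\S7.5]{Q} gives an exact sequence
\[
0\to\CH_0(X)\to K^{(1)}\xrightarrow{\ z\ }Z_1(X)\to0,
\]
and we have $[F(1)]-[F]=h\cdot z(F)$. For a curve $C$, the sheaves $\omega_C$ and $\cO_C$ have the same cycle. So we can define
\[
K_C=[\omega_C]-[\cO_C]\in\CH_0(X).
\]
If $C$ is smooth, this is the class of a canonical divisor of $C$.

\begin{theorem}\label{thm!curves}
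Assume $X$ is an arithmetically Gorenstein scheme of dimension at least $4$ over an algebraically closed field. Two curves $C,C'\subset X$ are evenly linked on $X$ if and only if their Rao modules are isomorphic up to shift and
\[
K_C-K_{C'}\in h\cdot\CH_1(X).
\]
The map $C\mapsto K_C$ is a bijection from the liaison classes of arithmetically Cohen--Macaulay curves onto the image of $2\CH_0(X)$ in $\CH_0(X)/h\cdot\CH_1(X)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm!curves}}

The map $\delta$ preserves $1$-cycles, so $\delta-1$ maps $K^{(1)}$ to $\CH_0(X)$. On $\CH_0(X)$ it is multiplication by $-2$. If $F$ is the sheaf of a symmetric module, then $\delta[F]=[F(t)]$ for some $t$, so $(\delta-1)[F]=t\,h\cdot z(F)$. Hence $\delta-1$ induces a homomorphism
\[
\kappa\colon\Gamma_c(R)\to\CH_0(X)/h\cdot\CH_1(X),
\]
which sends the class of a curve $C$ to $K_C$. By Theorems~\ref{thm!cm} and \ref{thm!unmixed}, it is enough to show that $\CH_0(X)\to\Gamma_c(R)$ is surjective and that $\kappa$ is injective.

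Assume $Y\subset X$ is a complete intersection curve. Call a sheaf $F$ on $Y$ of pure dimension $1$ \emph{symmetric} if it has a perfect symmetric pairing with values in a twist of $\cO_Y$. Then $\bigoplus_nH^0(F(n))$ is a symmetric module, so $[F]=0$ in $\Gamma_c(R)$.

Assume $\nu\colon\tilde C\to X$ is the normalization of an integral curve, and choose $Y$ containing its image. Since $\operatorname{Pic}^0(\tilde C)$ is divisible, there is a line bundle $\vartheta$ with $\vartheta^{2}\iso\omega_{\tilde C}$. By duality for the finite map $\tilde C\to Y$, the sheaf $\nu_*\vartheta$ is symmetric. Its cycle is $\nu(\tilde C)$. Therefore $K^{(1)}$ is generated by such sheaves together with $\CH_0(X)$, and $\CH_0(X)\to\Gamma_c(R)$ is surjective.

It remains to show that a $0$-cycle $y$ with $2y\in h\cdot\CH_1(X)$ has class $0$ in $\Gamma_c(R)$. A rational function on a curve is a quotient of two rational sections of $\cO(1)$. So there is an equality of cycles
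\[
2y=\textstyle\sum_i\pm\,\nu_{i*}\dv(s_i),
\]
where $\nu_i\colon\tilde C_i\to X$ are normalizations of integral curves and $s_i$ is a nonzero rational section of $\nu_i^*\cO(1)$. The cycles $\nu_{i*}\dv(s_i)$ vanish in $\Gamma_c(R)$, by Lemma~\ref{lem!group}(a). Adding some of them to $y$, we may assume that all signs are positive.

Choose $\vartheta_i$ as above, divisors $E_i$ with $\dv(s_i)+2E_i\geq0$, and $Y$ containing all the curves. The sections $s_i$ define a symmetric pairing $\beta$ on
\[
F=\textstyle\bigoplus_i\nu_{i*}\vartheta_i(-E_i)
\]
with values in $\omega_Y(1)$. It embeds $F$ in its dual $F^\#=\mathcal Hom(F,\omega_Y(1))$. The cokernel has the cycle $2y+2\sum_i\nu_{i*}E_i$, so it has even length at each point.

Assume $N=(F^\#/F)_p$ is nonzero for some point $p$. Extending $\beta$ to rational sections gives a perfect symmetric pairing on $N$. Its values lie in the total quotient ring of $\cO_{Y,p}$ modulo $\cO_{Y,p}$, which is the injective hull of $k$. We claim that the socle of $N$ contains some $v\neq0$ with $\beta(v,v)=0$. If the socle has dimension at least $2$, this holds because $k$ is algebraically closed. Otherwise $N$, being self-dual, is cyclic of length at least $2$. Its socle then lies in $\fm_pN$, which is orthogonal to the socle.

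Enlarge $F$ by a lift of $v$. The pairing still takes values in $\omega_Y(1)$, and $N$ is replaced by $v^\perp/kv$, whose length is smaller by $2$. Repeating this, we reach a symmetric sheaf $F'$ with
\[
[F']=[F]+y+\textstyle\sum_i\nu_{i*}E_i=\sum_i[\nu_{i*}\vartheta_i]+y .
\]
Hence $y=0$ in $\Gamma_c(R)$. \qed

\subsection{Examples}\label{subs!examples}

We work over the complex numbers.

\begin{example}
Assume $X\subset\PP^n$, $n\geq5$, is a smooth hypersurface of degree $d\geq 2$. If $d\leq n$, then $X$ is rationally connected and contains a line. So $\CH_0(X)=\Z=h\cdot\CH_1(X)$, and the Rao module classifies the curves on $X$ up to even liaison.

If $d>n$, then $H^0(\omega_X)\neq0$. By Bloch and Srinivas \cite{BS}, $\CH_0(X)\otimes\Q$ is then not supported on a divisor. But $h\cdot\CH_1(X)$ is supported on a fixed hyperplane section. Hence the arithmetically Cohen--Macaulay curves on $X$ fall into infinitely many liaison classes.
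\end{example}

\begin{example}
Assume $X$ is the cubic Veronese embedding of $\PP^5$. It is arithmetically Gorenstein, and $\CH_0(X)/h\cdot\CH_1(X)=\Z/3$. So the even liaison class of a curve on $X$ is determined by its Rao module and its arithmetic genus modulo $3$. The arithmetically Cohen--Macaulay curves form exactly three classes, and the glicci ones are those of genus $1$ modulo $3$.
\end{example}

\begin{example}
Assume $X$ is a smooth quadric of dimension $2m$. The difference of two $m$-planes from different families has infinite order modulo $h\cdot\CH_{m+1}(X)$. Assume $3\leq c<m$ and $m-c$ is odd. By Proposition~\ref{prop!rational} and Theorem~\ref{thm!cm}, there are infinitely many liaison classes of arithmetically Cohen--Macaulay subschemes of codimension $c$. This happens although every such subscheme is rationally equivalent to a multiple of $h^c$.
\end{example}

\end{document}
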